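\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bB}{{\mathbf{B}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bD}{{\mathbf{D}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bX}{{\mathbf{X}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\ad}{{\operatorname{ad}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Sh}{{\operatorname{Sh}}}
\newcommand{\St}{{\operatorname{St}}}
\newcommand{\Tr}{{\operatorname{Tr}}}
\newcommand{\RLG}{{R_\bL^\bG}}
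\newcommand{\sR}{{{}^*\!R}}
\newcommand{\tbG}{{\tilde\bG}}
\newcommand{\tw}[1]{{}^{#1}\!}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\let\eps=\epsilon
\let\la=\lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Block distribution and the dual group]{Block distribution of characters and\\ Brauer induction in the dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a formula which computes Brauer contributions of a finite reductive
group with connected centre inside the dual group, from the values of unipotent
characters on $\ell$-sections. It holds for every non-defining prime~$\ell$.
As a consequence, the $\ell$-block of any irreducible character is obtained by
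Brauer induction from the block of its Jordan correspondent. This makes a
theorem of Kessar and Malle quantitative, and removes from it both the twin
ambiguity and the assumption on the ambient group. For unipotent blocks we also
obtain a symmetric formula relating the $\ell$-sections of any finite reductive
group to those of its dual.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}   \label{sec:intro}

The partition of the irreducible characters of a finite group $G$ into
$\ell$-blocks is the starting point of its $\ell$-modular representation theory.
It is controlled by Brauer's \emph{contributions}
$$\frac1{|G|}\sum_{g\in G_{\ell'}}\chi(g)\psi(g^{-1})\qquad(\chi,\psi\in\Irr(G)),$$
where $G_{\ell'}$ is the set of $\ell$-regular elements: the blocks are the
classes of the equivalence relation generated by their non-vanishing. For a
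finite reductive group one would like to read off the blocks, and if possible
the contributions themselves, from Lusztig's labelling of the characters.

Let $\bG$ be connected reductive in characteristic $p\ne\ell$ with connected
centre, let $F$ be a Frobenius map and $\bG^*$ the dual group. For semisimple
$r\in\bG^{*F}$ put $\bC_r:=C_{\bG^*}(r)$, and let $\chi_{r,\eta}\in\cE(\bG^F,r)$
be the Jordan correspondent of the unipotent character $\eta$ of $\bC_r^F$.
The blocks of classical groups were found by Fong and Srinivasan
\cite{FS82,FS89}. Unipotent blocks in general are due to Brou\'e--Malle--Michel
\cite{BMM}, Cabanes--Enguehard \cite{CE94} and, at bad primes, Enguehard
\cite{En00}. The other blocks were parametrised in \cite{CE99} and \cite{KM13}.
Building on this, Kessar and Malle \cite[Thm~1]{KM23} proved the following when
$\bG$ is a Levi subgroup of a group with connected centre and simple, simply
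connected derived subgroup. For a semisimple $\ell'$-element $s$ and an
$\ell$-element $t\in\bC_s^F$, the block of $\chi_{st,\eta}$ lies in the image of
the block of $\eta$ under a map $\bar J_t$ built from $e$-cuspidal pairs. In
type $E_8$ this image may be a pair of ``twin'' blocks, and it is left open
which of the two contains the character.

Our main result is an exact formula for contributions, from which the block
distribution can be read off. Here $\eps_\bH$ is $-1$ raised to the relative
rank of $\bH$.

\begin{thmA}   \label{thm:A}
 Let $\bG$ be any connected reductive group in characteristic $p$ with
 connected centre, $F:\bG\to\bG$ a Frobenius map and $\ell\ne p$ a prime. Let
 $s\in\bG^{*F}$ be a semisimple $\ell'$-element and $t\in\bC_s^F$ an
 $\ell$-element. Then for all unipotent characters $\mu$ of $\bC_s^F$ and
 $\eta$ of $\bC_{st}^F$ we have
 $$\frac1{|\bG^F|}\sum_{g\in\bG^F_{\ell'}}\chi_{st,\eta}(g)\,\chi_{s,\mu}(g^{-1})
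   =\frac{\eps_{\bC_s}\eps_{\bC_{st}}}{|\bC_{st}^F|}
    \sum_{y\in(\bC_{st}^F)_{\ell'}}\mu(ty)\,\eta(y^{-1}).$$
\end{thmA}

Thus $t$, which labels a character on the left, becomes an argument of a
character on the right. For odd $\ell$, and for all $\ell$ in exceptional
types, the formula determines the restriction of $\chi_{st,\eta}$ to the
$\ell$-regular elements in terms of $\cE(\bG^F,s)$, and with it all
contributions (Proposition~\ref{prop:span}).

Brauer's second main theorem applies to the right hand side. This leads to the
following, where $b(\eta)$ is the $\ell$-block of $\eta$ and the exponent denotes
Brauer induction from $\bC_{st}^F=C_{\bC_s^F}(t)$.

\begin{thmA}   \label{thm:B}
 Let $\bG$, $\ell$ and $s$ be as in Theorem~$\ref{thm:A}$. There is a bijection
 $b\mapsto B(b)$ from the unipotent $\ell$-blocks of $\bC_s^F$ to the
 $\ell$-blocks of $\bG^F$ in $\cE_\ell(\bG^F,s)$ such that
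 $$\Irr(B(b))=\big\{\chi_{st,\eta}\mid t\in\bC_s^F\text{ an $\ell$-element},\
   \eta\in\cE(\bC_{st}^F,1),\ b(\eta)^{\bC_s^F}=b\big\}.$$
\end{thmA}

So \cite[Thm~1]{KM23} holds for all groups with connected centre, with single
blocks in place of twins, and $\bar J_t$ can be taken to be Brauer induction in
the dual group. The proof does not use the tables of isolated blocks. We also
obtain, for all types and all non-defining primes, an analogue of the dual
defect groups of Fong and Srinivasan:

\begin{corA}   \label{cor:C}
 The block $B(b)$ meets $\cE(\bG^F,st)$ if and only if $t$ is
 $\bC_s^F$-conjugate to an element of a defect group of $b$.
\end{corA}

For $s=1$, Theorem~\ref{thm:A} is a special case of a formula which is symmetric
in $\bG$ and $\bG^*$ and needs no assumption on the centre. We write $d^x$ for
the generalised decomposition map, and $\Psi_t^\bG(\eta)$ for the signed Jordan
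correspondent of $\eta$, restricted from a regular embedding if necessary (see
Sections~\ref{sec:general} and~\ref{sec:descent}).

\begin{thmA}   \label{thm:D}
 Let $\bG$ be any connected reductive group in characteristic $p\ne\ell$ with
 a Frobenius map $F$, and let $x\in\bG^F$, $t\in\bG^{*F}$ be $\ell$-elements.
 Then for all unipotent characters $\mu$ of $C_\bG^\circ(x)^F$ and $\eta$ of
 $C_{\bG^*}^\circ(t)^F$ we have
 $$\scal{d^x\Psi_t^\bG(\eta)}{\mu}=\scal{d^t\Psi_x^{\bG^*}(\mu)}{\eta}.$$
\end{thmA}

Let us comment on related work. At good primes $C_{\bG^*}(t)$ is a Levi
subgroup, and passing from $st$ to $s$ by Lusztig induction is the method of
Geck--Hiss \cite{GH91} and of \cite{CE94}. For unipotent blocks, a link with
Brauer induction is implicit in \cite{CE94} and \cite{En00}, where one relation
on $e$-cuspidal pairs governs both the characters and the Brauer pairs.
Eteve \cite{Et} has constructed by categorical methods a Jordan decomposition
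which commutes with Lusztig induction, and which comes from an equivalence over
$\overline\ZZ_\ell$ when $\ell$ is not a torsion prime for $\bG^*$. That
equivalence compares $\bG$ with the group dual to $\bC_s$. Our formula
concerns the $\ell$-sections of $\bC_s^F$ itself, and includes the torsion
primes.

It is natural to expect Theorem~\ref{thm:A} to hold also when $Z(\bG)$ is
disconnected, with the unipotent characters of the full centralisers. We do not
prove this. For such groups Theorem~\ref{thm:D} only concerns sums over orbits
of diagonal automorphisms, and Theorem~\ref{thm:B} gives the blocks only up to
these automorphisms. Suzuki and Ree groups are not considered.

Section~\ref{sec:general} collects background material. In
Section~\ref{sec:RLG} we establish the commutation of Jordan decomposition with
Lusztig induction in the form needed here. Theorem~\ref{thm:A} is proved in
Section~\ref{sec:formula}, Theorem~\ref{thm:B} and Corollary~\ref{cor:C} in
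Section~\ref{sec:blocks}, and Theorem~\ref{thm:D} in Section~\ref{sec:descent}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On Jordan decomposition and decomposition maps}   \label{sec:general}

\subsection{Notation and background results}
Our general references are \cite{DM20} and \cite{GM20}. Throughout, $\bG$ and
$\bH$ are connected reductive groups over $\overline\FF_p$ with Frobenius maps
$F$ for an $\FF_q$-structure, and Levi subgroups are $F$-stable. We write
$\cU(\bH)$ for the real span of the unipotent characters of $\bH^F$, and we
identify unipotent characters along isotypies. Lusztig induction of unipotent
characters depends neither on the parabolic subgroup nor, with the usual
labelling, on $q$ \cite[Thm~1.33]{BMM}. The Mackey formula holds if $q>2$, or if
there is no $F$-stable component of type $E_n$ \cite{BM11}.

For semisimple $x\in\bH^F$ put $\bH_x:=C_\bH^\circ(x)$. Recall that $x$ is
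\emph{isolated} if $Z^\circ(\bH_x)=Z^\circ(\bH)$. If $\bM$ is a Levi subgroup of
$\bH_x$, we call $\bL:=C_\bH(Z^\circ(\bM))$ the \emph{envelope} of $\bM$. It is
a Levi subgroup of $\bH$ with $\bL_x=\bM$, the element $x$ is isolated in
$\bL$, and $\bL\ne\bH$ unless $\bM=\bH_x$ and $x$ is isolated in $\bH$.

Fix a prime $\ell\ne p$. For an $\ell$-element $x\in\bH^F$ and a class function
$f$ on $\bH^F$, let $d^xf$ be the class function on $\bH_x^F$ with value $f(xy)$
at $\ell$-regular elements $y$, and $0$ elsewhere. Thus $d^1$ is an orthogonal
projection and the contributions are the rational numbers
$\scal{d^1\chi}{\psi}$. If $\bL\le\bH$ is a Levi subgroup and $x\in\bL^F$, then
by \cite[Thm~21.4]{CE}
\begin{equation}   \label{eq:d res}
 d^x\circ\sR_\bL^\bH=\sR_{\bL_x}^{\bH_x}\circ d^x.
\end{equation}
In particular $d^1$ commutes with Lusztig restriction and induction. The adjoint
form of \eqref{eq:d res} is as follows (compare the character formula
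\cite[Prop.~10.1.2]{DM20}). For any $\ell$-element $x\in\bH^F$ and class
functions $f$ on $\bL^F$ and $f'$ on $\bH_x^F$,
\begin{equation}   \label{eq:d ind}
 \scal{d^xR_\bL^\bH f}{f'}=\sum_g\big\langle d^{x'}f,\,
   \sR_{\bL_{x'}}^{\bH_{x'}}(\tw{g}f')\big\rangle,\qquad x':=\tw{g}x,
\end{equation}
where $g$ runs over $\bL^F\backslash\{g\in\bH^F\mid\tw{g}x\in\bL\}/\bH_x^F$.

We will use the following facts on blocks. In (B2) and (B3) the centraliser
$C_\bH(x)$ is assumed to be connected.
\begin{enumerate}[(B1)]
 \item Irreducible characters $\chi,\psi$ with $\scal{d^1\chi}{\psi}\ne0$ lie in
  the same block. Conversely, if they lie in the same block and $\psi$ has
  height zero, then $\scal{d^1\chi}{\psi}\ne0$ (Brauer, see
  \cite[Ch.~3]{Na98}).
 \item If $\mu\in\Irr(\bH^F)$ and $\eta\in\Irr(\bH_x^F)$ satisfy
  $\scal{d^x\mu}{\eta}\ne0$, then $b(\eta)^{\bH^F}=b(\mu)$ (Brauer's second main
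  theorem).
 \item Each $\cE_\ell(\bH^F,s)$ is a union of blocks, and a block of $\bH_x^F$ is
  unipotent if and only if its induced block is \cite[Thms~2.2 and~3.2]{BM89}.
 \item For every $\chi\in\cE_\ell(\bH^F,s)$ there is $\psi\in\cE(\bH^F,s)$ with
  $\scal{d^1\chi}{\psi}\ne0$ (Hiss, see \cite[Lemma~2.7]{KM23}).
\end{enumerate}

\subsection{Generalities on Jordan decomposition}
Let $Z(\bG)$ be connected, so that all $\bC_r$ are connected. We extend
$$\Psi_r^\bG(\eta):=\eps_\bG\eps_{\bC_r}\chi_{r,\eta}$$
linearly to an isometry on $\cU(\bC_r)$. The Jordan decomposition of Digne and
Michel \cite[\S6 and Thm~7.1]{DM90} (see also \cite[Thm~2.1]{SFTV}) has the
following properties.
\begin{enumerate}[(J1)]
 \item $\Psi_r^\bG(R_{\bT^*}^{\bC_r}(1))=R_\bT^\bG(\hat r)$ for all $F$-stable
  maximal tori $\bT^*\le\bC_r$.
 \item $\Psi_1^\bG$ preserves eigenvalues of Frobenius, and the labelling of the
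  principal series by characters of the Hecke algebra. Together with (J1) this
  determines $\Psi_1^\bG$.
 \item $\Psi_{zr}^\bG(\eta)=\hat z\,\Psi_r^\bG(\eta)$ for $z\in Z(\bG^*)^F$.
 \item $\Psi_r^\bG=\RLG\circ\Psi_r^\bL$ if $\bC_r\le\bL^*$.
 \item The maps $\Psi_r^\bG$ are compatible with conjugation, isotypies, direct
  products and restriction of scalars.
\end{enumerate}
We use these maps, except that for two series of $E_8$, and accordingly for
groups with $E_8$ as a direct factor, we take the maps constructed in
Proposition~\ref{prop:E8}. By Remark~\ref{rem:DM} this is not really a change.

\subsection{Compatibility with isotypies}

\begin{lem}   \label{lem:isotypy}
 \begin{enumerate}[\rm(a)]
  \item Let $\varphi:\bH'\to\bH$ be a surjection whose kernel is a central torus
   $\bS$. For class functions $f,f'$ on $\bH^F$ we have
   $\scal{d^1(f\circ\varphi)}{f'\circ\varphi}=|\bS^F|_\ell^{-1}\scal{d^1f}{f'}$.
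  \item Let $[\bH',\bH']\le\bH\le\bH'$. For $f,f'\in\CC\cE_\ell(\bH'^F,1)$ we have
   $$\scal{d^1f|_{\bH^F}}{f'|_{\bH^F}}=|\bH'^F:\bH^F|_\ell\,\scal{d^1f}{f'}.$$
  \item In both situations, two unipotent characters lie in the same block of
   $\bH^F$ if and only if they lie in the same block of $\bH'^F$.
 \end{enumerate}
\end{lem}

\begin{proof}
In (a), each $\ell$-regular element of $\bH^F$ has exactly $|\bS^F|_{\ell'}$
preimages that are $\ell$-regular. In (b), the left hand side is
$\sum_\la\scal{d^1f}{\la f'}$, with $\la$ running over $\Irr(\bH'^F/\bH^F)$.
If $\la$ has $\ell$-power order the summand is $\scal{d^1f}{f'}$. Otherwise it
vanishes, as tensoring with $\la$ moves $\cE_\ell(\bH'^F,1)$ to a disjoint union
of blocks.

For central quotients, (c) is a general fact \cite[Thms~9.9 and~9.10]{Na98}. In
the situation of (b), unipotent blocks of $\bH^F$ are $\bH'^F$-stable. The blocks
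covering one of them form an orbit under $\Irr(\bH'^F/\bH^F)$, and by the previous
argument exactly one of them is unipotent.
\end{proof}

\begin{lem}   \label{lem:cover}
 Let $Z(\bG)$ be connected. There are groups $\bG'$ and $\tbG$ with connected
 centre and $F$-equivariant surjections $\bG\leftarrow\bG'\to\tbG$, whose kernels
 are central tori, such that $\tbG$ is a direct product of restrictions of
 scalars of groups with simple, simply connected derived subgroup, and
 $\bG'^{*F}=Z(\bG'^*)^F\,\tbG^{*F}$.
\end{lem}

\begin{proof}
Let $\tbG$ be a product of regular embeddings, of the stated form, of the
$F$-simple factors of the simply connected cover of $[\bG,\bG]$. Put
$\bG':=\bG\times_{\bG_\ad}\tbG$. We have $\bG'^*=Z(\bG'^*)\tbG^*$, and
$Z(\bG'^*)\cap\tbG^*=Z(\tbG^*)$ is connected because $[\tbG,\tbG]$ is simply
connected. Now apply the Lang--Steinberg theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
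\section{Jordan decomposition and Lusztig induction}   \label{sec:RLG}

In this section $Z(\bG)$ is connected.

\begin{thm}   \label{thm:comm}
 Let $\bL$ be a Levi subgroup of a parabolic subgroup $\bP\le\bG$, and let
 $r\in\bL^{*F}$ be semisimple. Then
 \begin{equation}   \label{eq:comm}
  R_{\bL\le\bP}^\bG\circ\Psi_r^\bL=\Psi_r^\bG\circ R_{C_{\bL^*}(r)}^{\bC_r}.
 \end{equation}
\end{thm}

This is an auxiliary result and we do not claim it as new. For his own Jordan
decomposition it is proved by Eteve \cite{Et}. By \cite[Thms~4.7.2
and~4.7.5]{GM20}, formula \eqref{eq:comm} holds in the following cases:
\begin{enumerate}[(i)]
 \item all components of $\bG$ are of classical type and $F$ induces no triality;
 \item $\bG$ is simple of adjoint type, $q>2$, and $\bC_r$ is not of type
  $E_7A_1$ or $E_6A_2$ in $E_8$.
\end{enumerate}
We give a direct proof of the rest. It starts from a result of
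Bonnaf\'e--Dat--Rouquier.

\begin{lem}   \label{lem:BDR}
 \begin{enumerate}[\rm(a)]
  \item On $\cE(\bL^F,r)$, the map $R_{\bL\le\bP}^\bG$ depends only on
   $\bP^*\cap\bC_r$.
  \item Let $\bM\ge\bL$ be a Levi subgroup of a parabolic subgroup $\bP_1$ with
   $\bP^*\cap\bC_r\le\bP_1^*$. Then
   $R_{\bL\le\bP}^\bG=R_{\bM\le\bP_1}^\bG\circ R_{\bL\le\bP\cap\bM}^\bM$ on
   $\cE(\bL^F,r)$.
 \end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds up to a sign by \cite[Thm~1.3]{BDR}, and degrees show that the
sign is $+$. For (b), use (a) to replace $\bP$ by $(\bP\cap\bM)R_u(\bP_1)$, and
apply transitivity.
\end{proof}

\subsection{Two Lusztig series in $E_8$}
Here we adapt the Shintani descent method of Asai, Digne--Michel \cite{DM85}
and Shoji \cite{Sh87}.

\begin{prop}   \label{prop:E8}
 Let $\bG$ be simple of type $E_8$ and $\bC_r=\bK_1\bK_2$, with $\bK_1$ of type
 $E_{9-k}$ and $\bK_2$ of type $A_{k-1}$, where $k\in\{2,3\}$. There is a
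 bijection $\eta\mapsto\chi_{r,\eta}$ satisfying {\rm(J1)} such that
 \eqref{eq:comm} holds whenever $\bL^*=\bK_1\bS$ for an $F$-stable maximal torus
 $\bS$ of $\bK_2$.
\end{prop}

\begin{proof}
\emph{Step 1: Reformulation.}
Let $\bP_0$ be the standard parabolic subgroup of type $E_{9-k}$, with Levi
subgroup $\bL_0$, simple roots $I$ and radical $\bD=Z(\bL_0)R_u(\bP_0)$. Put
$\bH:=\bP_0/\bD$, a simple group of adjoint type with dual $[\bL_0^*,\bL_0^*]$.
The element $r$ is conjugate to a generator $r_0$ of $Z(\bH^*)$, which has
order~$k$.

Let $N$ be the stabiliser of $I$ in the Weyl group $W$, and $W_0\cong\mathfrak{S}_k$
the subgroup fixing $I$ pointwise. The stabiliser of $r_0$ in $W$ is
$W_I\times W_0$. By \cite{Ho80}, if $k=2$ then $N=W_0=\langle u\rangle$ with $u$
of length~57. If $k=3$ then $N$ is dihedral of order~12, generated by a simple
reflection $u_1$ and an involution $u_0$ of length~27 in the parabolic subgroup
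of type $E_7$. Lengths add along reduced words in $u_0,u_1$, and
$W_0=\langle u_1,u_0u_1u_0\rangle$. The Tits representatives $\dot w\in\bG^F$,
$w\in N$, preserve the pinning of $\bL_0$. So they act on $\bH$ through $N/W_0$,
and $w\mapsto\dot wZ(\bL_0)$ is a homomorphism.

Put $c:=u_0$ if $k=3$ and $q\equiv2\pmod3$, and $c:=1$ otherwise. Then
$W_0c=\{w\in N\mid wF(r_0)=r_0\}$, and for all $w\in W_0c$ the map $\dot wF$
induces the same Frobenius map $F'$ on $\bH$. The group $\bG^F\times\bH^{F'}$ acts on
$$\bX_w:=\{y\bD\in\bG/\bD\mid y^{-1}F(y)\in\bD\dot w\bD\}$$
by $y\mapsto gyl^{-1}$. Let $R_w$ be the map defined by $H_c^*(\bX_w)$ on
$V:=\CC\cE(\bH^{F'},r_0)$. It is inflation followed by Lusztig induction from the
Levi subgroup dual to $\bK_1\bS_w$, where $\bS_w\le\bK_2$ is a maximal torus of
type $w$. Up to $\bC_r^F$-conjugacy, every choice of $\bS$ and of
$\bP^*\cap\bC_r$ occurs for some $w\in W_0c$.

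We have $R_{\bS_w}^{\bK_2}(1)=\sum_\phi\tilde\phi(w)\rho_\phi$, where $\phi$ runs
over $\Irr(W_0)$, $\tilde\phi$ is an extension of $\phi$ to $W_0\langle c\rangle$,
and the $\pm\rho_\phi$ are the unipotent characters of $\bK_2^F$. We will find
linear maps $\Theta_\phi$ on $V$ with
\begin{equation}   \label{eq:goal}
 R_w=\sum_\phi\tilde\phi(w)\,\Theta_\phi\qquad\text{for all }w\in W_0c,
\end{equation}
such that the $\Theta_\phi(\la)$, $\la\in\cE(\bH^{F'},r_0)$, are pairwise distinct
irreducible characters up to sign. This suffices. Indeed, put
$\Psi_r^\bG(\eta\otimes\rho_\phi):=\Theta_\phi(\Psi_{r_0}^\bH(\eta))$ for
$\eta\in\cU(\bK_1)$. Then \eqref{eq:comm} holds for $\bL^*=\bK_1\bS$ by
Lemma~\ref{lem:BDR}(a), and (J1) follows by transitivity. In turn, (J1) shows
that the signs are as required and that all of $\cE(\bG^F,r)$ is reached.
\smallskip

\emph{Step 2: A Hecke algebra.}
Let $m$ be a multiple of a sufficiently divisible even integer $m_0\ge6$, and put
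$Q:=q^m$, $\Gamma:=\bG^{F^m}$, $\Lambda:=\bH^{F^m}$. The correspondences
\begin{equation}   \label{eq:Sh}
 g=aF^m(a)^{-1}\leftrightarrow g'=a^{-1}F(a),\qquad
 l=bF^m(b)^{-1}\leftrightarrow l'=b^{-1}F'(b)
\end{equation}
define the Shintani isometries $\Sh$ from class functions on the cosets
$\Gamma F$ and $\Lambda F'$ to class functions on $\bG^F$ and $\bH^{F'}$. Let
$\theta$ be the linear character of $\Lambda$ of order $k$ which descends to
$\hat r_0$, and put $\cE:=\theta\cdot\cE(\Lambda,1)$. Every $E\in\cE$ is
$F'$-stable; choose an extension $\tilde E$. By Shoji \cite[Thm~2.2]{Sh92} the
descents of the unipotent characters span the unipotent class functions. So the
$\Sh(\tilde E)$ form an orthonormal basis of $V$.

The $\Gamma\times\Lambda$-module $\cM:=\CC[\Gamma/\bD^{F^m}]$ has the summand
$\cM_0:=\bigoplus_{E\in\cE}R(E)\otimes E^*$, where $R$ denotes Harish-Chandra
induction. For $w\in N$ let $T_w\in\End_\Gamma(\cM)$ send $y\bD$ to the sum of
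the $x\bD$ with $x^{-1}y\in\bD\dot w\bD$. Then $T_wT_{w'}=T_{ww'}$ if lengths
add. As $r_0$ is central in $\bL_0^*$, only elements of $W_I\times W_0$ contribute
to the Mackey formula for $\scal{R(E)}{R(E')}$. Hence the $R(E)$ are pairwise
disjoint, and $\End_\Gamma(R(E))$ has basis $\{T_w\mid w\in W_0\}$. Moreover, any
$\Gamma\times\Lambda$-endomorphism of $\cM$ supported outside the double cosets
$\bP_0\dot w\bP_0$, $w\in W_0$, is zero on $\cM_0$. The same holds with
$\theta^{-1}$ in place of $\theta$.

Let $k=3$. By the above, $T_{u_0}^2=Q^{27}$ on the summands for $\theta^{\pm1}$,
so $\gamma:=Q^{-27/2}T_{u_0}$ is an involution there. A computation in
$\operatorname{SL}_2$ shows that $h_1:=T_{u_1}$ satisfies $h_1^2=(Q-1)h_1+Q$. With
$h_2:=\gamma h_1\gamma$, the relation $(h_1\gamma)^3=(\gamma h_1)^3$ gives
$h_1h_2h_1=h_2h_1h_2$. So $h_1$ and $h_2$ identify each $\End_\Gamma(R(E))$ with
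the Iwahori--Hecke algebra of $W_0$ with parameter $Q$.

Let $k=2$. Then $T_u^2=Q^{57}+\omega_E(z)T_u$ on $R(E)$, where $\omega_E$ is the
central character and $z\in Z(\ZZ\Lambda)$ does not depend on $E$. Write
$E=\theta\la$. The character $R(E)$ has two constituents, and under any Jordan
decomposition its uniform projection corresponds to that of
$\la\otimes(1+\St)$. Since unipotent characters have non-zero uniform
projections, the two constituents have the uniform projections of $\la\otimes1$
and $\la\otimes\St$. So their degrees have ratio $Q$. As $T_u$ has trace zero on
$R(E)$, its eigenvalues are $\delta Q^{29}$ and $-\delta Q^{28}$ for a sign
$\delta$, and
$$\omega_E(z)=\delta\,Q^{28}(Q-1).$$
We claim that $\delta$ does not depend on $E$. Let $\ell_2$ and $\ell_9$ be
primitive prime divisors of $q^{2m}-1$ and $q^{9m}-1$. They are larger than~7 and
do not divide $Q(Q-1)$, so $\delta$ is constant on $\ell_d$-blocks for $d=2,9$.
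By \cite[Thm~5.24]{BMM} it is then constant on the $d$-Harish-Chandra series of
unipotent characters $\la$. The six 2-series of $E_7$ contain, respectively,
$$1,\quad\phi_{56,3},\quad(E_6[\zeta_3],1),\quad(E_6[\zeta_3^2],1),\quad
  \phi_{512,11},\quad\phi_{512,12}.$$
The degrees of these characters are prime to $\Phi_9$ (see
\cite[\S13.9]{Ca85}), so they all lie in the principal 9-series. This proves the
claim. Now $h_1:=\delta Q^{-28}T_u$ identifies each $\End_\Gamma(R(E))$ with the
Iwahori--Hecke algebra of $W_0$ with parameter $Q$.
\smallskip

\emph{Step 3: Counting points.}
In both cases $R(E)=\bigoplus_\phi\rho_{\phi,E}\otimes M_\phi$, where the $M_\phi$
are the simple modules of the Hecke algebra and the $\rho_{\phi,E}$ are pairwise
non-isomorphic simple $\Gamma$-modules. Put $\sigma:=F$ if $c=1$, and
$\sigma:=\gamma F$ otherwise. Then $\sigma^m=1$, and $\sigma$ stabilises each
$\rho_{\phi,E}\otimes M_\phi\otimes E^*$. It acts there as a tensor product. We
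take its third factor to be dual to $\tilde E$, and its second to be the
identity if $c=1$ and an involution inducing $\gamma$ otherwise. The first factor
then defines an extension $\tilde\rho_{\phi,E}$. Put
$\Theta_\phi^{(m)}(\Sh\tilde E):=\Sh(\tilde\rho_{\phi,E})$. The maps
$\Theta_\phi^{(m)}$ are isometries on $V$ with mutually orthogonal images.

Define $R_w^{(m)}$ like $R_w$, but using the trace of $(g,l)F^m$ on
$H_c^*(\bX_w)$ instead of that of $(g,l)$. This trace is the number of fixed
points. The substitution $y=axb^{-1}$, with $a,b$ as in \eqref{eq:Sh}, turns it
into
$$\big|\{x\bD\in\Gamma/\bD^{F^m}\mid x^{-1}g'F(x)\in\bD l'\dot w\bD\}\big|
  =\Tr\big((g',l')T_wF,\cM\big).$$
Therefore
\begin{equation}   \label{eq:count}
 R_w^{(m)}=\delta_w\,Q^{a_w}\sum_\phi\tilde\phi_Q(w)\,\Theta_\phi^{(m)}
  \qquad\text{for all }w\in W_0c.
\end{equation}
Here $a_w\in\frac12\ZZ$ is independent of $m$, and $\delta_w=1$ except that
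$\delta_u=\delta$. The $\tilde\phi_Q(w)$ are the (twisted) character values of the
Hecke algebra. They are polynomials in $Q^{1/2}$ over $\ZZ$, which specialise to
$\tilde\phi(w)$ at $Q^{1/2}=1$.
\smallskip

\emph{Step 4: Varying $m$.}
Consider the matrix of $\Theta_\phi^{(m)}$ with respect to the irreducible
characters, and put $n:=|\bG^F||\bH^{F'}|$. By \eqref{eq:count},
$\Theta_\phi^{(m)}$ is a rational linear combination of the $R_w^{(m)}$, so its
entries lie in $\QQ(\zeta_n)$. The Galois conjugates of this matrix are again
isometries, so all conjugates of its entries have absolute value at most~1. The
entries become algebraic integers after multiplication by $n$, since the values
of $\Sh(\tilde E)$ and $\Sh(\tilde\rho_{\phi,E})$ are algebraic integers. Hence
only finitely many matrices occur. So there are infinitely many $m$ for which
$\delta$ and all $\Theta_\phi:=\Theta_\phi^{(m)}$ are the same.

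On the other hand $R_w^{(m)}=\sum_\alpha\alpha^{m/m_0}R_{w,\alpha}$, where $\alpha$
runs over the eigenvalues of $F^{m_0}$ on $H_c^*(\bX_w)$, the $R_{w,\alpha}$ have
integral matrices, and $\sum_\alpha R_{w,\alpha}=R_w$. We may choose $m_0$ such
that the group generated by $q^{m_0/2}$ and all these $\alpha$ is torsion free.
By the Skolem--Mahler--Lech theorem, a non-trivial linear combination of the
functions $j\mapsto\alpha^j$, with $\alpha$ in such a group, has only finitely
many zeros. So we may compare the coefficients of the powers of $Q^{1/2}$ in
\eqref{eq:count}. Adding up these coefficients gives \eqref{eq:goal}, after
interchanging the two $\Theta_\phi$ if $\delta=-1$. Moreover each coefficient is
an integral matrix. For $w$ a (twisted) Coxeter element the values
$\tilde\phi_Q(w)$ are
$$(Q,-1),\qquad(Q^2,-Q,1)\qquad\text{or}\qquad(Q,\pm Q^{1/2},-1).$$
So every $\Theta_\phi$ is integral. Being isometries with orthogonal images, the
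$\Theta_\phi$ have the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comm}}
We use induction on the semisimple rank, and may assume $\bL\ne\bG$. Lusztig
induction commutes with inflation along central tori, with tensoring by the
characters $\hat z$, and with direct products. It also commutes with restriction
of scalars; here the choice of parabolic is immaterial, as the Mackey formula
holds when $F$ moves all components. By Lemma~\ref{lem:cover}, (J3) and (J5) we
may thus assume that $[\bG,\bG]$ is simple and simply connected. By (i) we may
assume that it is of exceptional type or of type $\tw3D_4$.

Suppose that $r$ is not isolated, and let $\bM^*\ne\bG^*$ be the envelope of
$\bC_r$. By (J4) and transitivity we may replace $\bL^*$ by the envelope of
$C_{\bL^*}(r)$, which lies in $\bM^*$. Then Lemma~\ref{lem:BDR}(b), induction and
(J4) give the claim.

Now let $r$ be isolated. If all components of $\bC_r$ have type $A$, all functions
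involved are uniform and (J1) applies. Otherwise, by \cite{B05}, either $r$ is
central or $\bC_r$ has one of the types
$$B_4,\ C_3A_1\ \text{ in }F_4;\qquad D_6A_1\ \text{ in }E_7;\qquad
  D_8,\ D_5A_3,\ E_6A_2,\ E_7A_1\ \text{ in }E_8.$$
In each case $r\in Z(\bG^*)^F[\bG^*,\bG^*]^F$. This is clear except for $D_6A_1$.
There the coset $rZ(\bG^*)$ contains exactly one conjugate of $\alpha^\vee(-1)$,
for $\alpha$ a root, and this element is therefore $F$-stable. So we may assume
that $\bG$ is simple of adjoint type. If $r=1$, the claim holds by (ii) for
$q>2$, and then for $q=2$ because it does not depend on $q$. The first five types
in the list only occur for odd $q$, so they are covered by (ii) as well.

Finally let $\bC_r=\bK_1\bK_2$ be as in Proposition~\ref{prop:E8}. As $\bK_2$ has
type $A$, the space $\cU(C_{\bL^*}(r))$ is spanned by functions induced from Levi
subgroups of the groups $\bK_1\bS$. By induction and transitivity we may assume
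$\bL^*\le\bK_1\bS$. Then $\bP^*\cap\bC_r\le\bK_1\bB$ for a Borel subgroup
$\bB\ge\bS$ of $\bK_2$. Choose $\bP_1^*\ge\bK_1\bB$ with Levi subgroup $\bK_1\bS$,
and conclude by Lemma~\ref{lem:BDR}(b), induction and
Proposition~\ref{prop:E8}.\qed

\begin{rem}   \label{rem:DM}
In the two series of Proposition~\ref{prop:E8}, $\Psi_r^\bG$ is determined by
\eqref{eq:comm} and the maps for proper Levi subgroups. So (J5) remains valid.
The conditions of \cite[Thm~7.1]{DM90} which involve Lusztig induction are
special cases of \eqref{eq:comm}. By the uniqueness asserted there, our maps
are those of Digne and Michel, which are the ones used in \cite{KM23}.
\end{rem}

Taking adjoints in \eqref{eq:comm}, one Lusztig series of $\bL^F$ at a time, we
obtain:

\begin{cor}   \label{cor:res}
 For semisimple $r\in\bG^{*F}$, $\eta\in\cU(\bC_r)$ and any Levi subgroup
 $\bL\le\bG$,
 $$\sR_\bL^\bG\,\Psi_r^\bG(\eta)=\sum_g\Psi_{r'}^\bL\big(
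   \sR_{C_{\bL^*}(r')}^{\bC_{r'}}(\tw{g}\eta)\big),\qquad r':=\tw{g}r,$$
 where $g$ runs over
 $\bL^{*F}\backslash\{g\in\bG^{*F}\mid\tw{g}r\in\bL^*\}/\bC_r^F$.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The formula for contributions}   \label{sec:formula}

\subsection{Absolutely cuspidal functions}
A class function on $\bH^F$ is \emph{absolutely cuspidal} if its Lusztig
restrictions to all proper Levi subgroups vanish. Let $\cU_c(\bH)$ be the space
of such functions in $\cU(\bH)$. It is the orthogonal complement of the span of
the unipotent functions induced from proper Levi subgroups, and it is the tensor
product of the corresponding spaces for the $F$-simple factors of $\bH_\ad$.
If $r$ is isolated and $\eta\in\cU_c(\bC_r)$, then $\Psi_r^\bG(\eta)$ is
absolutely cuspidal by Corollary~\ref{cor:res}.

We say \emph{type $BCD$} for the types $B_n$, $C_n$ ($n\ge2$) and $D_n$
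($n\ge4$), including $\tw3D_4$. In an adjoint group of type $BCD$, isolated
elements have order at most~2 \cite{B05}.

\begin{lem}   \label{lem:support}
 \begin{enumerate}[\rm(a)]
  \item An absolutely cuspidal function vanishes on all elements whose
   semisimple part is not isolated.
  \item If $p\ne2$ and $\bH$ has a component of type $BCD$, then every
   $f\in\cU_c(\bH)$ vanishes on the $2$-regular elements.
 \end{enumerate}
\end{lem}

\begin{proof}
If $g$ has semisimple part $x$ and $\bH_x\le\bL$, then $f(g)=\sR_\bL^\bH f(g)$ by
the character formula. This gives (a).

In (b) we may assume that $\bH$ is simple of adjoint type. By (a) it suffices to
show that $f$ vanishes on unipotent elements. By Shoji \cite{Sh95}, the unipotent
almost characters are multiples of the characteristic functions of the
$F$-stable unipotent character sheaves, and the uniform ones belong to the
principal series. Now $f$ is orthogonal to all uniform functions. So it only
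involves character sheaves induced from unipotent cuspidal character sheaves
$A_0$ on Levi subgroups $\bL$ which are not tori, hence are of type $BCD$. Such an
$A_0$ comes from $\bL_\ad$, where its support is the closure of a single
conjugacy class \cite{LuCS}. This class is not unipotent. Otherwise $A_0$ would
be fixed by tensoring with the local system of order two defined by a double
cover of $\bL_\ad$, whereas this moves $A_0$ out of the unipotent series. So the
support of the induced complex contains no unipotent element.
\end{proof}

The next two proofs use the following observation. Let $\bH$ be split of type
$B_4$, $F_4$ or $D_8$, and let $\bM$ be a split Levi subgroup of type $B_2$,
$B_2$ or $D_4$, respectively. Each $F$-stable conjugate $\bM_w$, for
$w\in N_\bH(\bM)/\bM$, has a non-zero unipotent function $f_w$ orthogonal to the
uniform ones, unique up to scalars. It is absolutely cuspidal, since proper Levi
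subgroups of $\bM_w$ have type $A$. It is fixed by $N_\bH(\bM_w)^F$, since the
characters in its family are. By the Mackey formula:
\begin{itemize}
 \item[($*$)] as $w$ runs over the conjugacy classes of $N_\bH(\bM)/\bM$, the
  functions $R_{\bM_w}^\bH(f_w)$ are non-zero, and orthogonal to each other and to
  all uniform functions.
\end{itemize}

\begin{lem}   \label{lem:isolated}
 Let $x\in\bH^F$ be isolated with $\cU_c(\bH_x)\ne0$. Then neither $\bH_x$ nor
 $\bH$ has a component of type $A$. The image of $x$ in each simple factor of
 $\bH_\ad$ has order at most~$2$, and it is trivial if that factor is of
 exceptional type.
\end{lem}

\begin{proof}
In type $A$ all unipotent functions are uniform, which gives the first
assertion. It remains to consider non-trivial isolated elements in exceptional
simple groups. By \cite{B05} their centralisers have a component of type $A$,
except for the split groups $B_4$ in $F_4$ and $D_8$ in $E_8$. These have 25 and
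120 unipotent characters, and the uniform subspaces have dimensions 20 and 100.
The groups $N_\bH(\bM)/\bM$ in ($*$) are $W(B_2)$ and $W(B_4)$, with 5 and 20
conjugacy classes. So $\cU_c=0$ in both cases.
\end{proof}

\begin{lem}   \label{lem:exc}
 Let $\bG$ be simple adjoint of exceptional type. Then
 $\scal{d^1\Psi_1^\bG(\eta)}{\Psi_1^\bG(\mu)}=\scal{d^1\eta}{\mu}$ for all
 $\eta,\mu\in\cU_c(\bG^*)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:isotypy}(a) and~(b) to a regular embedding of $\bG^*$. This
shows that the right hand side may be computed in $(\bG^*)_\ad\cong\bG$. So
$\Psi_1^\bG$ becomes a permutation $\iota$ of the unipotent characters of $\bG^F$,
and it suffices to show that $\iota$ is the identity on $\cU_c(\bG)$. In types
$E_n$ we have $\iota=1$ by (J2).

In types $G_2$ and $F_4$, $\iota$ acts on the principal series characters and on
the uniform almost characters by the graph automorphism of $W$. Let $n$ be the
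number of its 2-cycles on $\Irr(W)$. The cuspidal unipotent characters are
determined by their degrees and Frobenius eigenvalues, so they are fixed. In type
$G_2$ this accounts for all characters. In type $F_4$ there remain five characters
in the series above $B_2$, only two of which have the same degree
\cite[\S13.9]{Ca85}. Hence $\iota^2=1$, and the $(-1)$-eigenspace $Y$ of $\iota$
has dimension $n$ in type $G_2$, and at most $n+1$ in type $F_4$. Its uniform part
has dimension $n$.

In type $F_4$ we have $N_\bG(\bM)/\bM\cong W(B_2)$ in ($*$). Its two classes of
reflections $w,w'$ come from the Levi subgroups of types $B_3$ and $C_3$, so
duality interchanges them. By Theorem~\ref{thm:comm}, $\iota$ maps
$v:=R_{\bM_w}^\bG(f_w)$ to a multiple of $R_{\bM_{w'}}^\bG(f_{w'})$. So
$v-\iota(v)\in Y$ is not uniform. In both types, $Y$ is therefore spanned by
combinations of functions induced from proper Levi subgroups. Hence $\cU_c(\bG)$
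is orthogonal to $Y$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
We have to show that
\begin{equation}   \label{eq:main}
 \scal{d^1\Psi_{st}^\bG(\eta)}{\Psi_s^\bG(\mu)}=\scal{d^t\mu}{\eta}
 \qquad\text{for all }\eta\in\cU(\bC_{st}),\ \mu\in\cU(\bC_s).
\end{equation}
We use induction on the semisimple rank. For a torus both sides equal
$|\bG^F|_\ell^{-1}$ when $\eta=\mu=1$.
\smallskip

\emph{Step 1: We may assume that $[\bG,\bG]$ is simple.}
Let $\bG'\to\bG$ be a surjection whose kernel is a central torus $\bS$, so that
$\bG^*\le\bG'^*$. On passing from $\bG$ to $\bG'$, the left hand side of
\eqref{eq:main} is divided by $|\bS^F|_\ell$, by Lemma~\ref{lem:isotypy}(a). So is
the right hand side, by Lemma~\ref{lem:isotypy}(b). This applies because
$d^t\mu$ lies in the span of the unipotent blocks, by (B2) and (B3). Next, neither
side changes if $s$ is multiplied by a central $\ell'$-element and $t$ by a
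central $\ell$-element. Finally, both sides are multiplicative in direct products
and unchanged by restriction of scalars. Now use Lemma~\ref{lem:cover}.
\smallskip

\emph{Step 2: We may assume that $st$ is isolated and $\eta\in\cU_c(\bC_{st})$.}
Suppose that $\eta=R_\bM^{\bC_{st}}(\eta')$, where $\bM$ is a Levi subgroup of
$\bC_{st}$ whose envelope $\bL^*$ in $\bG^*$ is proper. Put
$\mu':=\sR_{C_{\bL^*}(s)}^{\bC_s}(\mu)$. By Theorem~\ref{thm:comm} the left hand
side of \eqref{eq:main} equals
$$\scal{d^1\Psi_{st}^\bL(\eta')}{\sR_\bL^\bG\Psi_s^\bG(\mu)}.$$
The first argument lies in the span of $\cE_\ell(\bL^F,s)$. So of the terms given
by Corollary~\ref{cor:res} for the second argument, only $\Psi_s^\bL(\mu')$
contributes. By induction and \eqref{eq:d res} we obtain
$$\scal{d^1\Psi_{st}^\bL(\eta')}{\Psi_s^\bL(\mu')}=\scal{d^t\mu'}{\eta'}
  =\scal{\sR_\bM^{\bC_{st}}d^t\mu}{\eta'}=\scal{d^t\mu}{\eta}.$$
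If $st$ is not isolated we can take $\bM=\bC_{st}$. Otherwise the argument applies
to all proper Levi subgroups $\bM$ of $\bC_{st}$.
\smallskip

\emph{Step 3: We may also assume that $\mu\in\cU_c(\bC_s)$.}
Suppose that $\mu$ is induced from a proper Levi subgroup $\bM$ of $\bC_s$. Then
$\Psi_s^\bG(\mu)$ is induced from a proper Levi subgroup of $\bG$, while
$d^1\Psi_{st}^\bG(\eta)$ is absolutely cuspidal. So the left hand side vanishes.
Since $st$ is isolated, $\bM_{t'}$ is proper in $\bC_{st'}$ for every
$\bC_s^F$-conjugate $t'\in\bM$ of $t$. So the right hand side vanishes by
\eqref{eq:d ind}.
\smallskip

\emph{Step 4: The cuspidal case.}
We may assume $\eta\ne0$, so Lemma~\ref{lem:isolated} applies to $st$. In
particular $\bG$ is not of type $A$. If $\bG$ is of exceptional type, then $s$ and
$t$ are central. As in Step~1 we may then assume that $s=t=1$ and that $\bG$ is
adjoint, and Lemma~\ref{lem:exc} applies. So let $\bG$ be of type $BCD$. Then
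$(st)^2$ is central, and all components of $\bC_{st}$ are of type $BCD$.

If $\ell=2$, then $p\ne2$ and $s$ is central. So
$\Psi_s^\bG(\mu)=\hat s\,\Psi_1^\bG(\mu)$ with $\Psi_1^\bG(\mu)\in\cU_c(\bG)$. By
Lemma~\ref{lem:support}(b) we have $d^1\Psi_s^\bG(\mu)=0$ and $d^1\eta=0$. Thus
both sides of \eqref{eq:main} vanish.

If $\ell$ is odd, then $t$ is central and we may assume $t=1$. By
Lemma~\ref{lem:support}(a), the functions $\Psi_s^\bG(\eta)$ and $\Psi_s^\bG(\mu)$
are supported on elements whose $\ell$-part is central. They are invariant under
translation by central $\ell$-elements, as $s$ is an $\ell'$-element. So the left
hand side equals $\scal{\eta}{\mu}/|Z(\bG)^F|_\ell$. In the same way the right hand
side equals $\scal{\eta}{\mu}/|Z(\bC_s)^F|_\ell$. Now $Z(\bC_s)/Z^\circ(\bC_s)$ is a
2-group, and
$$|Z^\circ(\bC_s)^F|=|Z^\circ(\bG^*)^F|=|Z(\bG)^F|.$$
This completes the proof.\qed

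\subsection{Restriction to $\ell$-regular elements}

\begin{prop}   \label{prop:span}
 In the situation of Theorem~$\ref{thm:A}$, assume that $\ell$ is odd or that
 $\bG$ has no component of type $BCD$. Then there is $\nu\in\cU(\bC_s)$ with
 $$\scal{d^1\nu}{\mu}=\scal{d^t\mu}{\eta}\qquad\text{for all }\mu\in\cU(\bC_s),$$
 and for any such $\nu$ we have $d^1\Psi_{st}^\bG(\eta)=d^1\Psi_s^\bG(\nu)$. If
 $\nu'$ belongs to $(t',\eta')$ in the same way, then
 $\scal{d^1\Psi_{st}^\bG(\eta)}{\Psi_{st'}^\bG(\eta')}=\scal{d^1\nu}{\nu'}$.
\end{prop}

\begin{proof}
By linearity we may assume $\eta=R_\bM^{\bC_{st}}(\eta_0)$ with
$0\ne\eta_0\in\cU_c(\bM)$, for a Levi subgroup $\bM\le\bC_{st}$ with envelope
$\bL^*$. Then $t$ is central in $\bL^*$. For odd $\ell$ this is
Lemma~\ref{lem:isolated}. In the other case we use in addition that the components
of type $BCD$ of $\bL^*$ have type $B_2$, $B_3$, $C_3$ or $D_n$ with $n\le7$. In
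these types the centraliser of any non-central isolated element has a component
of type $A$.

Hence $\bM=C_{\bL^*}(s)$. With $\nu:=R_\bM^{\bC_s}(\eta_0)$, Theorem~\ref{thm:comm}
and (J3) give
$$d^1\Psi_{st}^\bG(\eta)=\RLG\,d^1\big(\hat t\,\Psi_s^\bL(\eta_0)\big)
  =d^1\Psi_s^\bG(\nu).$$
By \eqref{eq:main}, applied to $t$ and to~1, this $\nu$ solves the stated equations.
If $\nu_0$ is the difference of two solutions, then $d^1\Psi_s^\bG(\nu_0)$ has norm
$\scal{d^1\nu_0}{\nu_0}=0$. The last assertion is again \eqref{eq:main} for $t=1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The block distribution}   \label{sec:blocks}

\begin{proof}[Proof of Theorem~$\ref{thm:B}$]
For $\chi=\chi_{st,\eta}$ put $\beta(\chi):=b(\eta)^{\bC_s^F}$. This is well defined,
since $\chi$ determines $(t,\eta)$ up to $\bC_s^F$-conjugacy. By
Theorem~\ref{thm:A} and (B2),
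\begin{equation}   \label{eq:link}
 \scal{d^1\chi}{\chi_{s,\mu}}\ne0\quad\Longrightarrow\quad\beta(\chi)=b(\mu).
\end{equation}
Let $B$ be a block in $\cE_\ell(\bG^F,s)$ and $\psi\in\Irr(B)$ of height zero. Given
$\chi\in\Irr(B)$, by (B4) there is $\mu$ with $\scal{d^1\chi}{\chi_{s,\mu}}\ne0$. By
(B1), $\chi_{s,\mu}$ lies in $B$ and $\scal{d^1\psi}{\chi_{s,\mu}}\ne0$. Now
\eqref{eq:link} shows that $\beta(\chi)=b(\mu)=\beta(\psi)$. So $\beta$ induces a
map from the blocks in $\cE_\ell(\bG^F,s)$ to the unipotent blocks of $\bC_s^F$. It is
surjective, as $\beta(\chi_{s,\mu})=b(\mu)$. It remains to show that it is injective.

First let $s=1$. For any connected reductive $\bH$, let $n(\bH)$ be the number of
unipotent blocks of $\bH^F$, and let $\bH\le\tilde\bH$ be a regular embedding. By
Lemma~\ref{lem:isotypy}(c) and the surjectivity just shown,
$$n(\bH)=n(\tilde\bH)\ge n(\tilde\bH^*)=n(\bH^*).$$
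Interchanging $\bH$ and $\bH^*$ gives equality. So $\beta$ is bijective when $s=1$.

Now let $s$ be arbitrary, and let $\mu,\mu'$ be unipotent characters in the same block
of $\bC_s^F$. By (B4) it suffices to show that $\chi_{s,\mu}$ and $\chi_{s,\mu'}$ lie in
the same block. Let $\bH$ be dual to $\bC_s$ and $\bH\le\tilde\bH$ a regular
embedding, with dual surjection $\tilde\bH^*\to\bC_s$. By Lemma~\ref{lem:isotypy}(c)
and the case $s=1$, the unipotent characters of $\tilde\bH^F$ corresponding to $\mu$
and $\mu'$ lie in one block. Let $(\tilde t,\eta)$ be the label of a character of
height zero in that block. By (B1) and Theorem~\ref{thm:A} for $\tilde\bH$,
$$\scal{d^{\tilde t}\mu}{\eta}\ne0\ne\scal{d^{\tilde t}\mu'}{\eta}.$$
Let $t\in\bC_s^F$ be the image of $\tilde t$. The centraliser of $\tilde t$ maps onto
the connected group $\bC_{st}$, and the kernel is a central torus. So
$\scal{d^t\mu}{\eta}\ne0\ne\scal{d^t\mu'}{\eta}$ by Lemma~\ref{lem:isotypy}(a). By
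Theorem~\ref{thm:A} for $\bG$ and (B1), both $\chi_{s,\mu}$ and $\chi_{s,\mu'}$ lie in
the block of $\chi_{st,\eta}$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:C}$]
The element $t$ is conjugate into a defect group of $b$ if and only if some block of
$C_{\bC_s^F}(t)=\bC_{st}^F$ induces to $b$. Such a block contains a unipotent
character, by (B3) and (B4). Now apply Theorem~\ref{thm:B}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Descent to groups with disconnected centre}   \label{sec:descent}

Now let $\bG$ be any connected reductive group, with a regular embedding
$\bG\le\tbG$. For semisimple $r\in\bG^{*F}$ choose a preimage $\tilde r\in\tbG^{*F}$.
Then $\cU(\bG^*_r)=\cU(C_{\tbG^*}(\tilde r))$, and we put
$$\Psi_r^\bG(\eta):=\Psi_{\tilde r}^\tbG(\eta)|_{\bG^F}.$$
By (J3) and (J5) this does not depend on the choices. Lusztig induction and
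restriction commute with restriction from $\tbG$ to $\bG$. Hence
Theorem~\ref{thm:comm} and Corollary~\ref{cor:res} remain valid, with connected
centralisers throughout. By Lemma~\ref{lem:isotypy}(a) and~(b), so does
\eqref{eq:main} for $s=t=1$. By (J2), the maps $\Psi_1^\bG$ and $\Psi_1^{\bG^*}$ are
mutually inverse. As usual, the pairings $(x,t)\mapsto\hat t(x)$ between dual tori
are normalised by the same choice of roots of unity for $\bG$ and $\bG^*$, so that
$\hat t(x)=\hat x(t)$.

\begin{proof}[Proof of Theorem~$\ref{thm:D}$]
We prove the formula for all $\mu\in\cU(\bG_x)$ and $\eta\in\cU(\bG^*_t)$, by
induction on the semisimple rank. Suppose that $\eta=R_\bM^{\bG^*_t}(\eta')$, where
$\bM$ has a proper envelope $\bL^*$. Let $g$ run over
$\bL^F\backslash\{g\in\bG^F\mid\tw{g}x\in\bL\}/\bG_x^F$, and put
$$x_g:=\tw{g}x,\qquad\mu_g:=\sR_{\bL_{x_g}}^{\bG_{x_g}}(\tw{g}\mu).$$
By Theorem~\ref{thm:comm} and \eqref{eq:d ind},
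$$\scal{d^x\Psi_t^\bG(\eta)}{\mu}=\sum_g\scal{d^{x_g}\Psi_t^\bL(\eta')}{\mu_g}.$$
By \eqref{eq:d res} and Corollary~\ref{cor:res} for $\bG^*$,
$$\scal{d^t\Psi_x^{\bG^*}(\mu)}{\eta}=\sum_g\scal{d^t\Psi_{x_g}^{\bL^*}(\mu_g)}{\eta'}.$$
These sums agree term by term, by induction. So we may assume that $t$ is isolated and
$0\ne\eta\in\cU_c(\bG^*_t)$. By symmetry we may also assume that $x$ is isolated and
$0\ne\mu\in\cU_c(\bG_x)$.

If $\ell=2$ and $\bG$ has a component of type $BCD$, then so do $\bG_x$ and $\bG^*_t$,
by Lemma~\ref{lem:isolated}. Then $d^1\mu=0$ and $d^1\eta=0$ by
Lemma~\ref{lem:support}(b), so both sides vanish. In all other cases $x$ and $t$ are
central, again by Lemma~\ref{lem:isolated}. The two sides are then
$$\hat t(x)\,\scal{d^1\Psi_1^\bG(\eta)}{\mu}\qquad\text{and}\qquad
  \hat x(t)\,\scal{d^1\Psi_1^{\bG^*}(\mu)}{\eta},$$
and they agree by \eqref{eq:main} for $s=t=1$.
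\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
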